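# Saturation for $E_6$, and small saturation factors for all simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kapovich–Millson saturation conjecture in type $E_6$. It follows that the optimal saturation factor of $F_4$ is $2$. For every simple group and any number of tensor factors, we show that it suffices to dilate the weights by a divisor of a single coefficient of the highest root. In type $A$ this gives a short new proof of the Knutson–Tao theorem. The saturation factors of $E_7$ and $E_8$ drop from $144$ and $3600$ to $6$ and $60$.

## 1. Introduction

Let $G$ be a simple, simply connected complex group with root lattice $Q$. For a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of dominant weights put
$$I(\lambda)=(V(\lambda_1)\otimes\cdots\otimes V(\lambda_n))^G .$$
Call $\lambda$ *admissible* if $\sum\lambda_i\in Q$ and $I(N\lambda)\neq0$ for some $N\geq1$. An integer $k\ge1$ is a *saturation factor* if $I(k\lambda)\ne0$ for every admissible triple. Kapovich and Millson [KM1] conjectured that $1$ is a saturation factor whenever $G$ is simply laced. Sam and Weyman [SW] name the search for exceptional analogues of the classical saturation theory as a motivation for their Littlewood varieties.

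**Previous results.**

- The conjecture holds in type $A$, by Knutson and Tao [KT]; see also [DW, Be].
- It holds for $D_4$ [KKM] and for $D_5,D_6$ [Ki]. A recent preprint of OpenAI [OA] proves it for all $D_n$.
- In types $B$ and $C$, $2$ is a saturation factor [BeK, Sa, HS].
- For every $G$, Kapovich and Millson [KM2] obtained the factor $k_G^2$, where $k_G$ is the least common multiple of the coefficients of the highest root.

To my knowledge, the conjecture was open for all three groups of type $E$.

**Theorem A.** *Let $G$ be any simple group and $\lambda$ an admissible $n$-tuple. Then $I(k\lambda)\ne0$ for some $k$ dividing a coefficient of the highest root. In particular, $k_G$ is a saturation factor.*

**Theorem B.** *Let $\lambda$ be an admissible triple.*

1. *In type $E_6$, $I(\lambda)\neq0$.*
2. *In type $E_7$, $I(k\lambda)\ne0$ for some $k\le3$.*
3. *In type $E_8$, $I(k\lambda)\ne0$ for some $k\le5$.*

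By Hong and Shen [HS, Theorem 1.2], a saturation factor $k$ for $E_6$ gives the factor $2k$ for $F_4$. Also $I(\lambda)\ne0$ implies $I(m\lambda)\ne0$ for all $m\ge1$. We therefore obtain these saturation factors.

| | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| From [KM2, HS] | 72 | 36 | 144 | 3600 |
| This paper | **2** | **1** | **6** | **60** |

The first two are optimal, since saturation fails for groups that are not simply laced [KM1]. I do not prove the conjecture for $E_7$ or $E_8$.

**Method.** The quotient of a product of flag varieties carries a logarithmic volume form, coming from the positive coordinates of Lusztig and Fock–Goncharov [FG]. A vanishing theorem then produces an invariant, unless the stabilizer of one particular point obstructs it (§2). To remove the obstruction, we use the flags to modify the trivial $G$-bundle on $\mathbf P^1$. If there is no invariant, a certain family of connections has polynomial parallel transport (§3). We contradict this at the points with an obstructing stabilizer (§§4–5).

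## 2. Proof of Theorem A

Fix opposite Borel subgroups $B=TU$ and $B^-$, and let $\bar G$ be the adjoint group. Let $M=\prod G/P_i$, where $P_i$ stabilizes the highest weight line of $V(\lambda_i)$. Let $L$ be the ample line bundle with $H^0(M,L)=\bigotimes V(\lambda_i)^*$. It is $\bar G$-linearized because $\sum\lambda_i\in Q$. Put $R_m=H^0(M,L^m)^G=I(m\lambda)^*$.

**Theorem 2.1.** *If $\lambda$ is admissible, there is a semistable point $x\in M$ with the following property: if $k\geq1$ and $G_x$ acts trivially on $L_x^k$, then $R_k\ne0$.*

We use the following theorem of Ambro and Fujino [Fu, Theorem 6.3(ii)].

> Let $f:Z\to Y$ be a morphism of projective varieties, with $Z$ smooth. Let $\Delta$ be a $\mathbf Q$-divisor with simple normal crossing support and coefficients in $[0,1]$. Let $F$ be a Cartier divisor such that $F-K_Z-\Delta$ is $\mathbf Q$-linearly equivalent to the pullback of an ample $\mathbf Q$-divisor. Then $H^1(Y,f_*\mathcal O_Z(F))=0$.

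*Proof of Theorem 2.1.* Adding zero weights, assume $n\ge6$. Put $X=(G/B)^n$ and $\mathcal K=\mathbf C(X)^G$, and pull $L$ back to $X$.

**Step 1: a volume form.** Let $p$ be the invariant section of $L_\rho\boxtimes L_\rho$ on $(G/B)^2$. It vanishes exactly at the pairs that are not opposite. Since $K_{G/B}=L_\rho^{-2}$,
$$\omega=\prod_{i\in\mathbf Z/n}p(B_i,B_{i+1})^{-1}$$
is an invariant rational top form on $X$ *without zeros*. Contracting it with the vector fields of a basis of $\mathfrak g$ gives a top form $\Omega$ of the field $\mathcal K$.

We claim that $\mathcal K$ is the function field of a torus $\mathbb S$ on which $\Omega$ is an invariant form. A general point of $X$ is conjugate to
$$(B,\ B^-,\ u_3B^-,\ u_3u_4B^-,\ \dots,\ u_3\cdots u_nB^-),$$
with $(u_j)\in U^{n-2}$ unique up to $T$. On this slice, $\omega$ divided by the invariant volume form of $G/T$ is a constant multiple of $\bigwedge_j\nu(u_j)$. Here $\nu=1/\big(p(B,\cdot)\,p(B^-,\cdot)\big)$ is a top form on $G/B^-$, restricted to $U$.

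Take the Bott–Samelson resolution of $G/B^-$ for a reduced word $(i_1,\dots,i_l)$ of $w_0$. The complement of its boundary divisors $\partial_1,\dots,\partial_l$ maps isomorphically onto the flags opposite to $B^-$. The $\partial_j$ are independent in the Picard group, and the canonical class is $-\sum\partial_j-L_\rho$ [BrK, §2.2]. So the pullback of $\nu$ has divisor $-\sum\partial_j-\operatorname{div}p(B,\cdot)$.

In the affine chart $u=x_{i_1}(t_1)\cdots x_{i_l}(t_l)$, we have $\partial_j=\{t_j=0\}$ and $p(B,\cdot)$ has no zeros. Hence $\nu=c\bigwedge d\log t_j$. The group $T$ acts on these coordinates by characters, and the quotient torus is the required $\mathbb S$.

In particular, $\Omega$ has at most simple poles on every smooth model of $\mathcal K$.

**Step 2: invariant divisors.** Consider the open subset of $X$ where $(B_1,B_2,B_3)$ is conjugate to $(B,B^-,uB^-)$, with all simple root coordinates of $u$ nonzero. Normalizing these coordinates to $1$ identifies it with $\bar G\times S'$, where $S'$ is smooth. Using $(B_4,B_5,B_6)$ instead gives an open subset $\bar G\times S''$.

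The complement of their union has codimension at least two. So every $G$-stable prime divisor of $X$ is the closure of $\bar G\times\Gamma$, for a prime divisor $\Gamma$ of $S'$ or $S''$. Since $\omega$ has no zeros,
$$\operatorname{ord}_\Gamma\Omega\le0. \tag{1}$$
The product decomposition also provides a nonzero invariant rational section $\tau$ of $L$.

**Step 3: a model.** Let $\pi:X^{ss}\to Y=\operatorname{Proj}\bigoplus R_m$ be the quotient map, and put $\mathcal L_m=(\pi_*L^m)^G$. Choose $N$ such that $\mathcal L_N$ is very ample and $\pi^*\mathcal L_N=L^N$. For $m\ge1$ we have $H^0(Y,\mathcal L_m)=R_m$, because a high power of a section of $\mathcal L_m$ is regular on the normal variety $X$.

The rational map $\mathbb S\dashrightarrow Y\subset\mathbf P^r$ is given by Laurent polynomials. Choose a primitive cocharacter of $\mathbb S$ taking distinct values on all the monomials that occur. The corresponding toric divisor $D_0$ maps to a single point $y\in Y$, whose coordinates are the coefficients of the lowest monomial. The form $\Omega$ has a pole along $D_0$.

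Let $Z$ be a smooth projective model of $\mathcal K$ with a morphism $f:Z\to Y$. Choose it to dominate compactifications of $S'$ and $S''$, and to contain $D_0$ as a divisor. View $\tau^N$ as a rational section of $f^*\mathcal L_N$, and put $\mathfrak L=\frac1N\operatorname{div}(\tau^N)$. After blowing up, the supports of $\mathfrak L$ and $\operatorname{div}\Omega$ together have simple normal crossings.

Define $F$ to be $\lfloor k\mathfrak L\rfloor$ along the poles of $\Omega$, and $\operatorname{div}\Omega+\lceil k\mathfrak L\rceil$ along all other prime divisors. Then
$$\Delta=F-\operatorname{div}\Omega-k\mathfrak L$$
has coefficients in $[0,1]$. We claim that $h\mapsto h\tau^k$ gives an isomorphism
$$f_*\mathcal O_Z(F)\cong\mathcal L_k. \tag{2}$$

Let $h$ be a section of the left side over an open set $Y'$. A polar divisor of $h\tau^k$ in $\pi^{-1}(Y')$ would be $G$-stable, so would come from some $\Gamma$ as in Step 2. Along $\Gamma$, the coefficient of $\mathfrak L$ is the integer $\operatorname{ord}\tau$. By (1), $F=k\mathfrak L$ there, so there is no such pole.

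Conversely, if $h\tau^k$ is regular over $Y'$, so is its $N$th power. Thus $\operatorname{div}h+k\mathfrak L\ge0$ over $Y'$. Since $F\ge\lfloor k\mathfrak L\rfloor$, this proves (2).

**Step 4: vanishing.** Let $x$ lie in the closed orbit of $M^{ss}$ over $y$, and suppose $G_x$ acts trivially on $L_x^k$. By reductivity, a nonzero invariant section on this orbit extends over an affine neighbourhood of $y$. After shrinking that neighbourhood, the extension $h\tau^k$ vanishes nowhere. So $\mathcal L_k$ is invertible near $y$, and $\operatorname{div}h+k\mathfrak L=0$ above that neighbourhood.

Consequently $D_0$ has coefficient $1$ in $\Delta$, and (2) gives $f_*\mathcal O_Z(F-D_0)=\mathfrak m_y\mathcal L_k$. The vanishing theorem with boundary $\Delta-D_0$ gives $H^1(Y,\mathfrak m_y\mathcal L_k)=0$. Hence $\mathcal L_k$ has a global section that is nonzero at $y$. ∎

*Proof of Theorem A.* Take $x$ from Theorem 2.1. Since $x$ is semistable, the character of $G_x$ on $L_x$ has finite order $k$, and $R_k\ne0$.

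The image of this character is generated by its value at an element $\sigma$ of finite order. After conjugating, $\sigma\in T$ comes from the fundamental alcove. Its connected centralizer $H$ then has as a base a proper subset $J$ of the extended Dynkin diagram $\{\alpha_0,\dots,\alpha_r\}$. Write $Q_H=\mathbf ZJ$.

A parabolic subgroup containing $\sigma$ contains a maximal torus of $H$. Therefore
$$x\in M_H:=\prod_i Hw_iP_i/P_i$$
for some Weyl group elements $w_i$. The centre of $H$ acts on $L_x$ by $-\mu$, where $\mu=\sum w_i\lambda_i\in Q$. Its identity component acts trivially, by semistability. So $\mu$ is torsion in $Q/Q_H$, and $k$ divides its order.

The only relation among the $\alpha_j$ is $\sum m_j\alpha_j=0$, where $m_0=1$ and the other $m_j$ are the coefficients of the highest root. Thus
$$(Q/Q_H)_{\rm tors}\ \text{ is cyclic of order }\ d=\gcd_{j\notin J}m_j,\ \text{ generated by }\ \sum_{j\notin J}\frac{m_j}{d}\alpha_j. \tag{3}$$
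Hence $k$ divides $d$. ∎

## 3. Bundles on the projective line

From now on $n=3$. Fix distinct *punctures* $z_1,z_2,z_3\in\mathbf C$. Put $D=z_1+z_2+z_3$ and $K=K_{\mathbf P^1}$, so that $K(D)\cong\mathcal O(1)$.

In this section the group is either $GL(V)$ or an adjoint group $\bar G$ of type $E$, and the $\lambda_i$ are cocharacters. In type $E$ we identify weights of $G$ with cocharacters of $\bar G$, using the form for which roots have square length $2$.

A point $x=(g_iP_i)\in M$ defines three filtrations on every representation $V$. The step $V_i^k$ is the $g_i$-translate of the sum of the $\lambda_i$-weight spaces of weight at least $k$. Let $E_x$ be the principal bundle that is trivial off $D$ and has the frame $g_i(z-z_i)^{-\lambda_i}$ at $z_i$. Local sections of $E_x(V)$ at $z_i$ are the Laurent series
$$\sum_k v_k(z-z_i)^{-k},\qquad v_k\in V_i^k .$$
The derivative $d$ is a logarithmic connection $\nabla$ on $E_x$. Its residues $A_i$ are conjugate to $-\lambda_i$.

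**Lemma 3.1.** *Let $G$ be of type $E$ and $\sum\lambda_i\in Q$. If some $E_x$ is trivial, then $I(\lambda)\neq0$.*

The invariant is the level one theta function; compare [KNR].

*Proof.* Topologically trivial bundles on $\mathbf P^1$ are classified by dominant $\gamma\in Q$. In the smooth stack of bundles, type $\gamma$ has codimension
$$h^1(\operatorname{ad}E)=\sum_{\alpha>0}\max\{(\alpha,\gamma)-1,0\}.$$
This is $0$ only for $\gamma=0$, and $1$ only for the highest root $\tilde\alpha$. Let $\Theta$ be the closure of the latter stratum. The determinant divisor of $R\Gamma(\operatorname{ad}E(-1))$ is a multiple of $\Theta$.

The multiple is $2h$, where $h$ is the Coxeter number. Indeed, a versal deformation of type $\tilde\alpha$ is induced, through the highest root $SL_2$, from the extensions of $\mathcal O(1)$ by $\mathcal O(-1)$ with class $\epsilon$. Under this $SL_2$,
$$\mathfrak g=\mathfrak{sl}_2\oplus(\mathbf C^2)^{2h-4}\oplus(\text{trivial}).$$
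Each $\mathbf C^2$ contributes a factor $\epsilon$. The summand $\mathfrak{sl}_2$ contributes the determinant of a $2\times2$ matrix homogeneous of degree $2$ in $\epsilon$.

On the $i$th factor of $M$, the determinant of cohomology has weight $\sum_\alpha(\alpha,\lambda_i)\alpha=2h\lambda_i$. So its inverse is $L^{2h}$. If some $E_x$ is trivial, $\Theta$ pulls back to a $G$-stable effective divisor on $M$. Its class is $L$, since $\operatorname{Pic}M$ is torsion free. Its equation is a nonzero element of $R_1$. ∎

Let $E$ be the isomorphism type of $E_x$ for general $x$, and let $M^\circ$ be the open set where $E_x\cong E$. Since $M^\circ$ is reduced, the pairs $(x,\iota:E\cong E_x)$ form an $\operatorname{Aut}(E)$-torsor over it. Let $\mathcal A$ be the Zariski closure of the set of all $\iota^*\nabla$, inside the affine space of logarithmic connections on $E$. It is irreducible, and all its members have trivial monodromy.

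Fix such a connection $\nabla$. A section $\eta$ of $\operatorname{ad}E\otimes K(D)$ has a residue $\operatorname{res}_i\eta$ in the fibre of $\operatorname{ad}E$ at $z_i$. Viewed as a rational $\mathfrak g$-valued form, it also has an ordinary residue $\operatorname{Res}_i\eta\in\mathfrak g$. The next lemma expresses the Lagrangian nature of the trivial monodromy locus.

**Lemma 3.2.** *Let $\eta\in H^0(\operatorname{ad}E\otimes K(D))$ have $\operatorname{res}_i\eta=[A_i,\xi_i]$. Suppose $\sum_i(\operatorname{res}_i\delta,\xi_i)=0$ for all $\delta\in T_\nabla\mathcal A$. Then $\eta\in T_\nabla\mathcal A$.*

*Proof.* First, any section of $\operatorname{ad}E\otimes K(D)$ of the form $d\chi$, with $\chi$ rational, is tangent to $\mathcal A$. To see this, let $c_i$ be the constant term of $\chi$ at $z_i$. Termwise integration shows that $\chi-c_i$ is a local section of $\operatorname{ad}E_x$. So over the dual numbers, $1+\epsilon\chi$ is an isomorphism
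$$(E_x,\ d+\epsilon\,d\chi)\cong(E_{x'},\ d),\qquad x_i'=(1+\epsilon c_i)x_i.$$

Now take any $a_1,a_2,a_3\in\mathfrak g$. The deformation of $E_x$ in this direction is trivial. So there is a rational $\chi$, regular off $D$, with $\chi-a_i$ a local section of $\operatorname{ad}E_x$ at each $z_i$. Then $\delta=d\chi$ is tangent to $\mathcal A$, and $\operatorname{res}_i\delta=[A_i,(\chi-a_i)(z_i)]$. The residue theorem for $(\chi,\eta)$ gives
$$\sum_i(a_i,\operatorname{Res}_i\eta)=-\sum_i\big((\chi-a_i)(z_i),[A_i,\xi_i]\big)=\sum_i(\operatorname{res}_i\delta,\xi_i)=0.$$
So all $\operatorname{Res}_i\eta$ vanish. Hence $\eta$ is exact, and therefore tangent. ∎

Call a pair $(\nabla,\varphi)$ *polynomial* if, for general $z_0$, the parallel transport of $\nabla+t\varphi$ from $z_0$ to $z$ is a polynomial in $t$ of degree bounded independently of $z$. Transport is computed in a fixed faithful representation.

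**Proposition 3.3.** *If $x\in M^\circ$ and $\varphi\in H^0(\operatorname{ad}E_x\otimes K)$, then $(\nabla,\varphi)$ is polynomial.*

*Proof.* By Lemma 3.2 with $\xi_i=0$, the constant vector field $\varphi$ is tangent to $\mathcal A$ along a dense subset. So it preserves the ideal of $\mathcal A$, and $\nabla+t\varphi\in\mathcal A$ for all $t$.

These connections have trivial monodromy and fixed residues. Their fundamental solutions, normalized at $z_0$, therefore lie in a fixed finite-dimensional space of rational functions of $z$. The coefficients are the unique solution of a linear system depending polynomially on $t$, so they are rational in $t$. They are also entire in $t$, hence polynomial. ∎

**Lemma 3.4.** *Let $(\nabla,\varphi)$ be polynomial, and grade $\mathfrak g$ by a rational cocharacter. Suppose that, in a holomorphic frame near a general point $z_0$,*
$$\nabla=d+A(z)\,dz,\quad A(z)\in\mathfrak g^{\ge-1},\qquad \varphi=\Phi(z)\,dz,\quad \Phi(z)\in\mathfrak g^{\ge\kappa},\quad\kappa\ge0.$$
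*Let $f$ be the degree $-1$ part of $A(z_0)$, and $e$ the degree $\kappa$ part of $\Phi(z_0)$. Then $f+e$ is nilpotent.*

*Proof.* Substitute $z=z_0+\epsilon\zeta$ and $t=\epsilon^{-\kappa-1}\tau$, and conjugate so that $\mathfrak g^j$ is multiplied by $\epsilon^j$. As $\epsilon\to0^+$, the connection tends to $d+(f+\tau e)\,d\zeta$. So $\exp(-\zeta(f+\tau e))$ has bounded degree in $\tau$. By homogeneity, $\operatorname{tr}(f+\tau e)^j$ is a multiple of $\tau^{j/(\kappa+1)}$. It therefore vanishes for all large $j$. ∎

We will contradict this using two variants of Kostant's cyclic elements.

**Lemma 3.5.** *The following elements of a simply laced $\mathfrak g$ are not nilpotent.*

*(a) Any combination, with nonzero coefficients, of $e_\gamma$ and the $e_{-\alpha}$ for $\alpha\in\Pi$. Here $\Pi$ is a base of a root subsystem, and $\gamma$ is a $\Pi$-dominant root that is a combination of $\Pi$ with all coefficients positive.*

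*(b) Any $\sum_{j=1}^3(X_j+Y_j)$ of the following form. Take roots forming an extended $E_6$ diagram, with centre $\alpha$, inner nodes $\beta_j$ and end nodes $\gamma_j$. Let $0\neq Y_j\in\mathfrak g_{\gamma_j}$ and $0\ne X_j\in\mathfrak g_{\beta_j}\oplus\mathfrak g_{\beta_j+\alpha}$. Identify the latter spaces with the standard representation of $SL_2(\alpha)$, and require the three lines $\mathbf CX_j$ to be distinct.*

*Proof.* Let $*$ be the Hermitian adjoint, with $e_\beta^*=e_{-\beta}$. It suffices to arrange $[X,X^*]=0$ by conjugating and scaling the given element $X$. Roots in different summands have nonpositive inner product, so all cross terms vanish. The torus and an overall scalar let us prescribe the norms of the summands.

In (a), $[X,X^*]=\sum|x_\beta|^2\beta$, where the $x_\beta$ are the coefficients of $X$. Choose the $|x_\beta|^2$ to give the positive relation among $\gamma$ and $-\Pi$.

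In (b), first use $SL_2(\alpha)$ to move the three lines to equally spaced points on a great circle of $\mathbf P^1$. Then take $|X_j|^2=2$ and $|Y_j|^2=1$. The $\mathfrak{sl}_2(\alpha)$-components cancel, and what remains is $\sum_j(2\beta_j+\alpha+\gamma_j)=0$. ∎

## 4. Vector spaces with three filtrations

Here the group is $GL(V)$, and $E$ denotes the vector bundle $E_x(V)$. The *flat* (that is, $\nabla$-stable) subbundles are the $E_x(V')$ for subspaces $V'\subset V$. The degree of $E_x(V')$ is the sum of the weights of the three induced filtrations; call it $\deg V'$. By the Hilbert–Mumford criterion, $x$ is semistable exactly when no subspace has larger slope $\deg/\dim$ than $V$.

The next proof is modelled on Schofield's induction [Sc].

**Lemma 4.1.** *If for general $x$ the bundle $E$ has a line summand of degree $<m$, then for every $x$ the space $V$ has a quotient of slope $<m$. Dually, a summand of degree $>m$ gives a subspace of slope $>m$. Here $m$ is any integer.*

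*Proof.* Shift the weights so that $m=0$, and induct on $\dim V$. By semicontinuity it suffices to treat $x\in M^\circ$. If $E$ has no positive summand, $V$ itself has negative degree. Otherwise take $0\ne s\in H^0(E(-\infty))$, and let $C\subset V$ be the span of its values.

We claim that every $s^\vee\in H^0(E^\vee(-\infty))$ annihilates $C$. By Proposition 3.3, $(\nabla,\ s\otimes s^\vee dz)$ is polynomial. Suppose that
$$k(z,w)=\langle s^\vee(z),s(w)\rangle=c(w)(z-w)^a+\cdots,\qquad c\ne0.$$
The coefficient of $t^j$ in the transport is, up to sign,
$$\int_{z>y_1>\dots>y_j>z_0}s(y_1)\,k(y_1,y_2)\cdots k(y_{j-1},y_j)\otimes s^\vee(y_j)\,dy.$$
As $z\to z_0$, its leading coefficient is a positive multiple of $c(z_0)^{j-1}s(z_0)\otimes s^\vee(z_0)$. This is nonzero for every $j$, a contradiction.

Now move the three filtrations by independent general automorphisms of $V$ that fix $C$ pointwise. The point stays in $M^\circ$, the function $s$ stays a section, and the filtrations on $V/C$ become general. By the claim, the bundle of $V/C$ has a negative summand. By induction, $V/C$ has a quotient of negative degree for all filtrations of this type, including the original ones. ∎

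For the rest of this section, $x$ is general and semistable. By Lemma 4.1, $E$ is trivial if $\deg V=0$. If $0<\deg V<\dim V$, then
$$E\cong\mathcal O(1)^{\deg V}\oplus\mathcal O^{\dim V-\deg V}.$$
Write $E_+$ for the first summand. The second fundamental form
$$v:E_+\to(E/E_+)\otimes K(D)$$
is then a constant matrix, and it is nonzero by semistability.

A filtration of $E$ by subbundles is *transversal* if $\nabla$ maps each step into the next, tensored with $K(D)$. The induced graded maps form a nilpotent endomorphism of a general graded fibre. Say that $V$ has *chain type* if there is a transversal filtration with $E_+$ as a step, such that this endomorphism is a sum of graded Jordan chains, each having the fraction $\deg V/\dim V$ of its vectors in $E_+$.

**Lemma 4.2.** *If $(\dim V,\deg V)$ is $(2,1)$, $(3,1)$ or $(4,2)$, then $V$ has chain type.*

*Proof.* For $(2,1)$, use $v\neq0$.

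For $(3,1)$, a flat plane $F\supset E_+$ would have $\deg F/E_+\ge0$, because $v\ne0$. It would then destabilize. So the successive derivatives of $E_+$ give a single chain.

For $(4,2)$, an invertible $v$ gives two chains of length two. If $v$ has rank one, then $\ker v$ and the preimage of $\operatorname{im}v$ have slopes $1$ and $2/3$. Neither is flat, so we obtain one chain of length four. ∎

**Proposition 4.3.** *If $(\dim V,\deg V)=(6,3)$, one of the following holds.*

**(I)** *$V$ has chain type.*

**(II)** *There is a transversal filtration $F_1\subset F_2\subset F_4\subset F_5\subset E$, indexed by rank, with all graded maps nonzero and $F_2\subset E_+\subset F_4$. The image of the incoming graded map, the kernel of the outgoing one, and $E_+/F_2$ are three distinct lines in a general fibre of $F_4/F_2$.*

**(III)** *There is a splitting $E=L_1\oplus\dots\oplus L_6$ into line bundles with $E_+=L_1\oplus L_2\oplus L_4$. The flag $F_j=L_1\oplus\dots\oplus L_j$ is transversal, with all graded maps $\theta_j:L_j\to L_{j+1}\otimes K(D)$ nonzero. At some puncture $z_i$, the map $\theta_3$ vanishes to order $k\ge1$ and*
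$$\operatorname{tr}(A_i|F_3)-\operatorname{tr}(A_i|E/F_3)=2(k-1). \tag{4}$$

*Proof.* If $v$ has rank $3$, then (I) holds.

**Step 1: $v$ has rank one.** The subbundle $F_2=\ker v\cong\mathcal O(1)^2$ is not flat. So the map $F_2\to(E_+/F_2)\otimes K(D)\cong\mathcal O(2)$ is nonzero, and its kernel $F_1$ has degree at least $0$.

Suppose $F_1$ is flat. Then $\deg F_1=0$ by semistability. Shift the weights, with total shift zero, so that its three weights are $0$. Put $C=\bigcap_iV_i^0$. Semistability gives $C\cap V_i^1=0$, so $E_x(C)$ is trivial. Thus $F_2/F_1\cong\mathcal O(2)$ maps nontrivially to $E_x(V/C)$.

Moving the filtrations by general automorphisms fixing $C$ pointwise keeps $x$ general and leaves $C$ unchanged. So Lemma 4.1 applies to $V/C$. It gives $V'\supset C$ with $\deg V'\ge q+1$, where $q=\dim V'/C$.

Put $V''=\sum_i(V_i^1\cap V')$. All weights of $V'/V''$ are nonpositive, so $\deg V''\ge q+1$. Each $V_i^1\cap V'$ embeds in $V'/C$. Therefore
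$$2q+2\le\dim V''\le\min(3q,6).$$
This forces $q=2$, with every $V_i^1\cap V'$ mapping onto $V'/C$. Then $\deg V'\ge6$, contradicting semistability.

So $F_1$ is not flat. The same argument for the dual space completes a single chain of length six, and (I) holds.

**Step 2: $v$ has rank two.** Let $s\in H^0(E(-\infty))$ span $F_1=\ker v$. Let $0\ne s^\vee\in H^0(E^\vee)$ annihilate the image of $v$, and put $F_5=\ker s^\vee$. By semistability neither $F_1$ nor $F_5$ is flat. So the transversal filtration $F_1\subset E_+\subset F_5\subset E$ has nonzero graded maps $\rho(z),\ v,\ \rho^\vee(z)$. The outer two are polynomials of degree at most one in $z$. Put
$$b(z,w)=\rho^\vee(w)\,v\,\rho(z).$$
If $b(z,z)\not\equiv0$, we get chains of lengths four and two, and (I) holds.

Otherwise $b(z,w)=b_0(z-w)$ for a constant $b_0$. Define subbundles by $F_2/F_1=\operatorname{im}\rho$ (saturated) and $F_4/E_+=\ker\rho^\vee$. Then $F_1\subset F_2\subset F_4\subset F_5\subset E$ is transversal with nonzero graded maps. The image line and the kernel line in $F_4/F_2$ both differ from $E_+/F_2$. If they differ from each other, (II) holds.

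So assume they coincide, and call this line $F_3/F_2$. The full flag $F_\bullet$ is transversal, and $\theta_1,\theta_2,\theta_4,\theta_5$ are nonzero. Put $r=6$ if $\theta_3\ne0$, and $r=3$ otherwise. The derivatives of $s$ generically span the flat subbundle $F_r$. Let $\mathfrak n_m$ be the bundle of endomorphisms mapping each $F_j$ into $F_{j-m}$.

**Step 3: a rigidity statement.** The bundle $\mathcal Hom(E/E_+,E_+)\otimes K(z_i)$ is trivial, so its sections correspond bijectively to their residues. We prove:

> $(*)$ Let $\eta$ be such a section, with values in $\mathfrak n_m$ for some $m\ge2$. Suppose its residue is $[A_i,\xi]$ with $\xi\in\mathfrak n_3$. Then on $F_r$ we have $\eta=\nabla\chi$, for a rational endomorphism $\chi\in\mathfrak n_{m+1}$ of $F_r$ that is regular off $D$.

The flag depends algebraically on the general point $\nabla\in\mathcal A$. Its derivative along $\delta\in T_\nabla\mathcal A$ is a global section $\zeta$ of $\mathcal End(E)/\mathfrak n_0$. Transversality gives $\operatorname{res}_i\delta\in[\zeta(z_i),A_i]+\mathfrak n_{-1}$. Hence
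$$\operatorname{tr}(\xi\operatorname{res}_i\delta)=\operatorname{Res}_{z_i}\operatorname{tr}(\zeta\eta)=0,$$
since $\operatorname{tr}(\zeta\eta)$ has no other pole. By Lemma 3.2, $\eta$ is tangent to $\mathcal A$.

The coordinates of $s$ in a flat frame span an $r$-dimensional space of rational functions with bounded poles. This defines a rational map from $\mathcal A$ to a Grassmannian. Deforming $\nabla$ along $\eta$ changes neither $s$, nor $s\wedge\nabla s\wedge\dots\wedge\nabla^{r-1}s$, nor the connection on $\det F_r$. So it preserves the Wronskian of this space, up to a scalar.

The Wronski map from the Grassmannian to projective space is finite, being a linear projection without base points; compare [EH]. It is therefore generically immersive on the image of $\mathcal A$. Thus the space of functions is itself unchanged to first order. So is the differential equation expressing $\nabla^rs$ through $s,\dots,\nabla^{r-1}s$.

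It follows that the map $1+\epsilon\chi$ sending $(\nabla+\epsilon\eta)^js$ to $\nabla^js$, for $0\le j<r$, intertwines the two connections. Hence $\eta=\nabla\chi$, and $\chi\in\mathfrak n_{m+1}$ by construction. Finally, $\chi$ is regular off $D$ because its derivative is. This proves $(*)$.

**Step 4: $b_0=0$.** Take $\xi=s\otimes s^\vee$ at $z_1$. Then
$$[A_1,\xi]=A_1s\otimes s^\vee-s\otimes s^\vee A_1$$
lies in $\mathcal Hom(E/E_+,E_+)$. The associated $\eta$ lies in $\mathfrak n_2$, because $F_2\subset E_+\subset F_4$.

If $r=3$, then $(*)$ says $\eta|_{F_3}=0$. But $\eta(\nabla^2s)$ is a nonzero multiple of $b(z,z_1)s$. So $b_0=0$.

If $r=6$, let $A$ be the connection matrix in a frame adapted to the flag. Then $(*)$ gives
$$\operatorname{tr}(A^2\eta)=\operatorname{tr}\big(A^2(d\chi+[A,\chi])\big)=0.$$
But $\operatorname{tr}(A^2\eta)$ is a nonzero multiple of $b(z_1,z)-b(z,z_1)$. Again $b_0=0$.

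**Step 5: case (III) holds.** Since $b\equiv0$, both $\rho$ and $\rho^\vee$ have constant direction. So $F_2\cong\mathcal O(1)^2$ and $F_4/E_+\cong\mathcal O$. The line bundle $F_3/F_2$ has degree at least $0$, as $\theta_2\ne0$. It maps nontrivially, hence isomorphically, to $F_4/E_+$.

Extensions between copies of $\mathcal O$ and $\mathcal O(1)$ split. We thus get the required splitting, with degrees $(1,1,0,1,0,0)$. Since $F_3$ has slope $2/3$, we have $\theta_3\ne0$. As logarithmic forms, $\theta_1,\dots,\theta_5$ have $1,0,2,0,1$ zeros respectively.

Choose any puncture $z_i$ with $\theta_3(z_i)\ne0$. Take numbers $\xi_{14},\xi_{25},\xi_{36}$ satisfying, at $z_i$,
$$\theta_1\xi_{14}=\theta_4\xi_{25},\qquad \theta_2\xi_{25}=\theta_5\xi_{36}. \tag{5}$$
For $\xi\in\mathfrak n_3$ with these entries, (5) says that the entries $24$ and $35$ of $[A_i,\xi]$ vanish. Since $\theta_2$ and $\theta_4$ are units, we can choose $\xi_{15}$ and $\xi_{26}$ to kill the entries $14$ and $36$ too. The remaining entries $13,15,16,25,26,46$ all lie in $\mathcal Hom(E/E_+,E_+)$. So $(*)$ applies, and each entry of $\eta$ is either zero or a nowhere vanishing section of $\mathcal O(1)\otimes K(z_i)$.

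The equation $\eta=\nabla\chi$ gives
$$\eta_{13}=-\theta_3\chi_{14},\quad \eta_{46}=\theta_3\chi_{36},\quad \theta_1\chi_{14}=\theta_4\chi_{25},\quad \theta_2\chi_{25}=\theta_5\chi_{36}. \tag{6}$$
In particular, $\xi_{14}=0$ if and only if $\xi_{36}=0$. We draw three conclusions.

- We have $\theta_1(z_i)\ne0$. Otherwise $(1,0,0)$ would solve (5).
- The map $\theta_3$ has no zero off $D$. Indeed, a nonzero solution of (5) has $\eta_{13}\neq0$, and $\chi_{14}$ is regular off $D$.
- The map $\theta_1$ has no zero off $D$. Apply $(*)$ with $m=4$ to the matrix unit $\xi=e_{16}$. This gives $0\ne\eta_{26}=\theta_1\chi_{16}$.

So the unique zero of $\theta_1$ is a zero of $\theta_3$. Hence there is a puncture $z_j\ne z_i$ where $\theta_3$ has order $k\geq1$ and $\theta_1$ has order $k-1$.

Use a nonzero solution of (5). By (6), the entries $\chi_{14},\chi_{25},\chi_{36}$ have orders $1-k,\ 0,\ 1-k$ at $z_j$. Regard $\chi$ as a triangular $3\times3$ block $E/F_3\to F_3$. Multiply the corresponding block of $\eta=\nabla\chi$ by $\chi^{-1}$ and take traces:
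$$d\log\det\chi+\operatorname{tr}A_{F_3}-\operatorname{tr}A_{E/F_3}=\eta_{25}/\chi_{25}.$$
Here $A_{F_3}$ and $A_{E/F_3}$ are the diagonal blocks of the connection form. The right side is regular at $z_j$. Taking residues gives (4). ∎

## 5. Proof of Theorem B

Consider the following subgroups $H$ of maximal rank, each obtained by deleting one node of the extended Dynkin diagram. The last column gives a summand $\mathfrak m$ of $\mathfrak g$, in terms of the standard representations of the factors of $H$.

| $G$ | $H$ | $Q/Q_H$ | $\mathfrak m$ |
|---|---|---|---|
| $E_6$ | $3A_2$ | $\mathbf Z/3$ | $\mathbf C^3\otimes\mathbf C^3\otimes\mathbf C^3$ |
| $E_6$ | $A_5+A_1$ | $\mathbf Z/2$ | $\bigwedge^3\mathbf C^6\otimes\mathbf C^2$ |
| $E_7$ | $2A_3+A_1$ | $\mathbf Z/4$ | $\bigwedge^2\mathbf C^4\otimes\bigwedge^2\mathbf C^4$ |
| $E_8$ | $A_5+A_2+A_1$ | $\mathbf Z/6$ | $\bigwedge^3\mathbf C^6\otimes\mathbf C^2$ |

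The weights of $\mathfrak m$ have order $3$ in $Q/Q_H$ in the first row, and order $2$ in the others.

**Proposition 5.1.** *Let $\lambda$ be a triple. Suppose that $M_H=\prod Hw_iP_i/P_i$ contains a semistable point, and that $\mu=\sum w_i\lambda_i$ is congruent modulo $Q_H$ to the weights of $\mathfrak m$. Then $I(\lambda)\neq0$.*

*Proof.* Take a general $x\in M_H$. Lift the cocharacters $w_i\lambda_i$ to the general linear group of each factor of $H$. Each standard representation becomes a general semistable filtered space. By the congruence, we can normalize $(\dim,\deg)$ to be $(3,1)$, $(6,3)$, $(4,2)$ or $(2,1)$ for the factors acting on $\mathfrak m$. The other factors can be normalized to degree $0$.

By Lemma 4.1, $E_x$ has the type of the highest weight of $\mathfrak m$, which is a root of $G$. So $h^1(\operatorname{ad}E_x)=1$. The summand $\mathcal O(2)$ of $\operatorname{ad}E_x$ lies in $E_x(\mathfrak m)$, and is the line determined by the top exterior powers of the bundles $E_+$. Let $\varphi$ be a nowhere vanishing section of $\mathcal O(2)\otimes K$.

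Suppose $I(\lambda)=0$. By Lemma 3.1, no point of $M$ gives the trivial bundle. By semicontinuity, $E_x$ then has the generic type for all of $M$. Proposition 3.3, applied to $\bar G$, shows that $(\nabla,\varphi)$ is polynomial. We derive a contradiction in each case of §4.

*All factors acting on $\mathfrak m$ have chain type.* Grade $\mathfrak g$ using the transversal filtrations. In Lemma 3.4, $f$ is a sum of negative simple root vectors for the type $A$ subsystems attached to the chains, and $e$ is a root vector $e_\gamma$. On each of these subsystems, $\gamma$ restricts to a fundamental weight. Every chain has the same fraction of its vectors in $E_+$ as its ambient space, so $\gamma$ lies in the span of these subsystems. It is therefore a positive combination of their simple roots. Lemma 3.5(a) now contradicts Lemma 3.4.

In the remaining cases $\mathfrak m=\bigwedge^3V\otimes W$, with $\dim V=6$ and $\dim W=2$. Let $a_1,\dots,a_5$ and $a'$ be the simple roots of these two factors, and let $\gamma$ be the highest weight of $\mathfrak m$. The roots $-a_1,\dots,-a_5,-a',\gamma$ form an extended $E_6$ diagram, with centre $-a_3$ and inner nodes $-a_2,-a_4,\gamma$. Write $W_+$ for the summand $\mathcal O(1)$ of $E_x(W)$.

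*Case (II).* Grade using the filtration in (II) and $W_+$. Then $f+e$ has the form of Lemma 3.5(b), its three lines being those in $F_4/F_2$. This again contradicts Lemma 3.4.

*Case (III).* Here $\varphi$ has root $\gamma-a_3$. Let $\psi=\varphi/\theta_3$, regarded as a rational section of the line $\bigwedge^3F_3\otimes W_+$ of root $\gamma$. Then $\varphi-\nabla\psi$ is nonzero and takes values in $\bigwedge^3F_3\otimes W'$, for a line subbundle $W'\ne W_+$.

The section $\psi$ commutes with both $\varphi$ and $\nabla\psi$, since the roots involved have positive inner product with $\gamma$. So the gauge transformation $\exp(t\psi)$, which is polynomial in $t$, takes $\nabla+t\varphi$ to $\nabla+t(\varphi-\nabla\psi)$. Thus $(\nabla,\varphi-\nabla\psi)$ is polynomial.

If $W'$ is not flat, grade using $F_\bullet$ and $W'$. Lemmas 3.4 and 3.5(a) give a contradiction as before.

So $W'$ is flat. Let $\bar\psi$ be the image of $\psi$ modulo $W'$. The component of $\nabla\bar\psi$ along $L_1\wedge L_2\wedge L_3$ then vanishes. Consider the puncture in (III).

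The second fundamental form of $W_+$ is an isomorphism. So the fibre of $W_+$ there is not an eigenline of the residue, while the fibre of $W'$ is. In particular, this semisimple residue is not scalar. Its traceless part acts on the quotient by $W'$ as a number $c\ne0$. Moreover $\bar\psi$ has order exactly $1-k$. The leading coefficient of the vanishing component gives
$$(1-k)+\tfrac12\big(\operatorname{tr}(A_i|F_3)-\operatorname{tr}(A_i|E/F_3)\big)+c=0.$$
By (4) this says $c=0$, a contradiction. ∎

*Proof of Theorem B.* Take $x,k,J,\mu,d$ from the proof of Theorem A, so that $I(k\lambda)\ne0$.

In type $E_6$, the numbers $m_j$ are $1,1,1,2,2,2,3$. If $k=1$ we are done.

If $k=3$, then $H$ has type $3A_2$ and $\mu$ is nonzero in $Q/Q_H$. After dualizing the three standard representations if necessary, Proposition 5.1 applies.

If $k=2$, then $J$ omits only nodes with coefficient $2$. Enlarge $J$ so that it omits just one. The enlarged $M_H$ still contains $x$, and $\mu$ remains nonzero in $Q/Q_H$ by (3). Proposition 5.1 applies with $H$ of type $A_5+A_1$. Thus $I(\lambda)\ne0$ in every case.

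In type $E_7$ we have $k\le4$. If $k=4$, then $H$ has type $2A_3+A_1$ and $\mu$ generates $\mathbf Z/4$. Proposition 5.1 applied to $2\lambda$ gives $I(2\lambda)\ne0$.

In type $E_8$ we have $k\le6$. If $k=6$, then $H$ has type $A_5+A_2+A_1$ and $\mu$ generates $\mathbf Z/6$. Proposition 5.1 applied to $3\lambda$ gives $I(3\lambda)\ne0$. ∎
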